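\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\darea}{\,\mathrm{darea}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainI}{Main Theorem I}
\newtheorem*{mainII}{Main Theorem II}

\begin{document}
\title{An explicit Willmore gap for surfaces of any genus in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Kusner's conjecture predicts that $\int|H|^2\geq 6\pi$ for every closed
surface in Euclidean space that is not a topological sphere. We prove the bound
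$9\pi/2$, for every topological type and in every codimension. The proof uses
mean curvature flow and an explicit entropy gap for self-shrinking surfaces of
arbitrary codimension.
\end{abstract}

{\bf Mathematics Classification:} 53C42 (Primary), 53E10, 58J35 (Secondary)

\section{Introduction}

Consider a closed connected surface $N$, orientable or not, and an immersion
$F:N\to\R^n$, $n\geq3$. We write $H$ for half the trace of the second
fundamental form $A$. The Willmore integral
$$\cW(F):=\int_N|H|^2\darea$$
does not change under M\"obius transformations that keep the surface bounded.
It is at least $4\pi$, with equality only for round spheres. Li and Yau
\cite{LY82} showed that $\cW(F)\geq 8\pi$ if $F$ is not an embedding.

How much energy does nontrivial topology cost? For the torus the answer
$2\pi^2$ was predicted by Willmore. For the projective plane the answer is
$6\pi$, the energy of the Veronese surface \cite{LY82}. The latter value is
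expected to be the smallest of all.

\begin{conjecture}\label{conj}
If $N$ is not diffeomorphic to $S^2$, then $\cW(F)\geq 6\pi$.
\end{conjecture}

For $n=4$ this is due to Kusner \cite{Kus96}; see also \cite{BK26}.
For $n=3$ it follows from the theorem of Marques and Neves \cite{MN14}, which
gives $\cW(F)\geq2\pi^2$ for all surfaces of positive genus. Their proof uses
parallel surfaces and is confined to codimension one.

In higher codimension, Willmore's inequality for tori was first known under
additional hypotheses, either on the conformal class \cite{LY82,MR86} or on the
Gaussian curvature of the induced metric \cite{Amm00}. Ni and Wang \cite{NW26}
have now proved it for all tori in all dimensions. They also announce
$\cW>6\pi$ for Klein bottles. Their method rests on the foliation of a flat
torus by closed geodesics.

Bernstein and Ketover \cite{BK26} reduced the case of non-orientable surfaces of
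odd genus to a question on minimal surfaces of low index. Building on this,
Carlotto, Li and Wang \cite{CLW26} proved Conjecture~\ref{conj} for surfaces in
$\R^4$ whose normal Euler number is not zero.

None of these results applies to an embedded orientable surface of genus two or
more in $\R^n$, $n\geq4$. For such surfaces Simon's work \cite{Sim93} yields
$\cW\geq4\pi+\varepsilon_n$ with some $\varepsilon_n>0$, and the infimum in a fixed
$\R^n$ tends to $8\pi$ as the genus tends to infinity \cite{KLS10}. Both
statements come from compactness arguments. The lack of a value for
$\varepsilon_n$ was already pointed out in \cite{Amm00}, and we know of no explicit
bound above $4\pi$ for general genus in the literature. Our first theorem gives
one. It depends neither on the topology nor on the dimension.

\begin{mainI}
Let $F:N\to\R^n$ be an immersion of a closed connected surface which is not
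diffeomorphic to $S^2$. Then
$$\cW(F)>\frac{9\pi}{2}.$$
\end{mainI}

This falls short of Conjecture~\ref{conj}, which we do not prove.
Section~\ref{limitsec} explains where the method stops.

The second theorem is the main tool. For a surface $M$ in $\R^n$, a point
$y\in\R^n$ and $s>0$ we put
$$\Theta(M;y,s):=\int_M\frac1{4\pi s}\,e^{-|x-y|^2/4s}\darea(x),\qquad
\lambda(M):=\sup_{y,s}\Theta(M;y,s).$$
The number $\lambda(M)$ is the \emph{entropy} of Colding and Minicozzi
\cite{CM12}. A \emph{self-shrinker} is a smooth properly embedded surface without
boundary satisfying $2H=-x^\perp/2$. Planes through the origin are self-shrinkers
of entropy $1$.

\begin{mainII}
Let $S\subset\R^n$ be a connected two-dimensional self-shrinker with
$\lambda(S)\leq1.215$. Then $S$ is a plane.
\end{mainII}

A gap of unspecified size follows from the regularity theorems of Brakke and
White \cite{Whi05}. For $n=3$ the sharp value is $4/e$
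\cite{CIMW13,BW17}, and we will use this fact.

The proof of Main Theorem~I goes as follows. By a M\"obius transformation we turn
the surface into an almost round sphere with all the excess energy near one
point. The Gaussian integrals at small scales are then bounded by an explicit
affine function of $\cW(F)$. If $\cW(F)\leq9\pi/2$, Main Theorem~II forbids
singularities of the mean curvature flow, and after a short time the surface is
a graph over the sphere. The genus never enters the estimates.

Several of the ideas have earlier sources. Ilmanen and White \cite{IW15} used
the singularities of mean curvature flow to turn topology into density bounds
for minimal hypercones. Our test vector field is a variant of the one in Simon's
monotonicity formula \cite{Sim93}, and the blow-up argument is White's
\cite{Whi05}. Cheng, Li and Yau \cite{CLY84} bounded the volume of minimal
submanifolds of spheres from below by comparing heat kernels and counting
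coordinate functions. Colding and Minicozzi \cite{CM20} bounded the codimension
of a self-shrinker by a multiple of its entropy, also by a dimension count. To
get a usable constant we compare heat kernels pointwise, at a time which depends
on the point.

\section{Lower bounds for the Willmore functional}\label{willsec}

Here we deduce Main Theorem~I from Main Theorem~II, whose proof is postponed to
Section~\ref{shrinksec}. Throughout, $\Lambda:=1.215$.

We begin with an estimate for the Gaussian integrals. For
$\sigma\in\{1/2,1\}$ set
$$c_\sigma:=\frac{2+\sigma}{2-\sigma}\,e^{-\sigma},\qquad
C_\sigma:=\frac{4}{2-\sigma}\,e^{-\sigma}.$$
In both cases $1<c_\sigma<C_\sigma<2$.

\begin{lemma}\label{gausslemma}
There is a continuous function $\kappa_\sigma:[0,\infty[\,\to\,]0,C_\sigma]$ with
limit $c_\sigma$ at infinity such that, for every closed immersed surface $M$ in
$\R^n$ and all $y\in\R^n$, $s>0$,
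$$\Theta(M;y,s)\leq\frac1{4\pi}\int_M
\kappa_\sigma\Bigl(\frac{|x-y|^2}{4s}\Bigr)\,|H|^2\darea .$$
\end{lemma}

\begin{proof}
We drop the index $\sigma$ and put $\psi(r):=c-e^{-r}>0$ for $r\geq0$. We first
show
\begin{equation}\label{psi}
\psi(r)-re^{-r}\geq \psi(r)^2/C .
\end{equation}
With $v=e^{-r}$ this says that
$$g(v):=(c-v)-(c-v)^2/C+v\log v$$
is nonnegative on $]0,1]$. We have $g'(v)=2(c-v)/C+\log v$ and
$g''(v)=1/v-2/C$. The point $v_0=e^{-\sigma}<C/2$ satisfies $c-v_0=\sigma C/2$,
which gives $g(v_0)=g'(v_0)=0$. As $g$ is convex on $]0,C/2]$, it is nonnegative
there. On $[C/2,1]$ it is concave, and $g(1)>0$. This proves \eqref{psi}. Hence
$$\kappa(r):=\frac{\psi(r)^2}{\psi(r)-re^{-r}}$$
is continuous, takes values in $]0,C]$ and tends to $c$.

Both sides of the asserted inequality are continuous in $y$, so we may assume
$y\notin M$. Let $X:=x-y$, $r:=|X|^2/4s$ and $Y:=X^\perp/|X|^2$. The vector field
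$V:=\psi(r)X/|X|^2$ has tangential divergence
$$\divg_MV=\frac{e^{-r}}{2s}+2\bigl(\psi-re^{-r}\bigr)|Y|^2 .$$
The first variation formula $\int\divg_MV=-2\int\langle H,V\rangle$ therefore
yields
$$2\pi\,\Theta(M;y,s)
=\int_M\Bigl(-2\psi\langle H,Y\rangle-2\bigl(\psi-re^{-r}\bigr)|Y|^2\Bigr)
\leq\frac12\int_M\kappa(r)\,|H|^2 .\qedhere$$
\end{proof}

Next we move the surface into a good position. Let $S^2$ be the unit sphere of
$\R^3\subset\R^n$.

\begin{lemma}\label{gaugelemma}
Let $M\subset\R^n$ be a closed embedded surface with $\cW(M)=4\pi(1+w)$. There
are M\"obius images $M^j$ of $M$, all contained in one compact set, with the
following properties.
\begin{enumerate}
\item[(a)] The area measures of $M^j$ converge weakly to that of $S^2$.
\item[(b)] For all sequences $y_j\in\R^n$ and $s_j\to0$,
$$\limsup_{j\to\infty}\Theta(M^j;y_j,s_j)\leq\frac{5+8w}{3\sqrt e}.$$
\end{enumerate}
\end{lemma}

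\begin{proof}
Fix $p\in M$. Since $M$ is embedded, the surfaces $j(M-p)$ converge to the plane
$T_pM$, smoothly on compact sets and with multiplicity one. Choose a M\"obius
transformation which maps $T_pM\cup\{\infty\}$ to $S^2$, and let $o\in S^2$ be the
image of $\infty$. For large $j$ let $M^j$ be the image of $j(M-p)$. These
surfaces stay in a compact set, and away from $o$ they converge smoothly to $S^2$
with multiplicity one. Moreover $\cW(M^j)=\cW(M)$.

Lemma~\ref{gausslemma} gives $\Theta(M^j;o,\delta^2)\leq2(1+w)$. So the area of
$M^j\cap B_\delta(o)$ is at most a constant times $\delta^2$, uniformly in $j$.
This proves (a).

The measures $\nu_j:=|H|^2\darea$ on $M^j$ have total mass $4\pi(1+w)$, and
$|H|=1$ on $S^2$. Hence they converge weakly to
$$\nu:=\darea_{S^2}+4\pi w\,\delta_o .$$
To prove (b) we may pass to a subsequence and assume $y_j\to y$, because the
Gaussian integrals tend to $0$ if $|y_j|\to\infty$. Take $\sigma=1/2$, so that
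$c=5/(3\sqrt e)$ and $C=8/(3\sqrt e)$. Outside $B_\delta(y)$ the functions
$\kappa(|x-y_j|^2/4s_j)$ converge uniformly to $c$, and they are everywhere at
most $C$. By Lemma~\ref{gausslemma},
$$\limsup_{j\to\infty}\Theta(M^j;y_j,s_j)\leq
c\,(1+w)+(C-c)\,\frac{\nu(\overline{B_\delta(y)})}{4\pi}.$$
As $\delta\to0$ the right hand side tends to a number not exceeding $c+Cw$.
\end{proof}

We now recall three facts on the mean curvature flow $\partial_tx=2H$. They hold
in every codimension.

\begin{enumerate}
\item[(F1)] A closed immersed surface has a smooth flow for a short time. The
flow continues as long as $|A|$ stays bounded. A bound for $|A|$ gives bounds for
all derivatives of $A$ at later times. See \cite{Smo12}.

\item[(F2)] Let $M_t$ be a smooth flow of properly immersed surfaces with
bounded curvature and finite entropy. Then $\Theta(M_t;y,s-t)$ is nonincreasing
in $t<s$. If $y\in M_s$, its limit for $t\nearrow s$ is at least the number of
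sheets through $y$. It is constant only if the flow shrinks homothetically
about $(y,s)$. This is Huisken's monotonicity formula \cite{Hui90}; see also
\cite{Whi05}.

\item[(F3)] Suppose that such a flow is defined for all $t\leq0$ and has
uniformly bounded entropy. Then a sequence of the surfaces $M_{-s}/\sqrt s$,
$s\to\infty$, converges as measures to an integral varifold $S$ with
$2H=-x^\perp/2$, and $\Theta(S;0,1)=\lim_{s\to\infty}\Theta(M_{-s};0,s)$. This
follows from (F2) and the compactness theorem for integral Brakke flows; see
\cite{Ilm94,Whi97}.
\end{enumerate}

\begin{lemma}\label{weaklemma}
Let $S\neq0$ be a two-dimensional integral varifold in $\R^n$ with
$2H=-x^\perp/2$ and $\lambda(S)\leq\Lambda$. Then $S$ is a plane through the
origin with multiplicity one.
\end{lemma}

\begin{proof}
The mean curvature is locally bounded. So at each point $y$ of the support the
density exists, and it equals $\lim_{s\to0}\Theta(S;y,s)\leq\Lambda<3/2$. Let $Z$
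be a tangent cone at $y$. It is a stationary integral cone, and its density is
less than $3/2$ everywhere.

A tangent cone of $Z$ at a point other than the vertex contains a line of
translations. It thus consists of $k$ half-planes, counted with multiplicity,
and $k/2<3/2$. Stationarity forces $k=2$ and the cone is a plane. By Allard's
theorem \cite{All72}, $Z$ is smooth away from the vertex. Its link is then a
union of great circles of total length less than $3\pi$, so $Z$ is a plane of
multiplicity one.

Allard's theorem and elliptic regularity now show that $S$ is a smooth properly
embedded surface of multiplicity one. By Main Theorem~II each component is a
plane, and the equation forces this plane to contain the origin. Since
$\Theta(S;0,1)<2$, there is only one component.
\end{proof}

\begin{proposition}\label{flowprop}
For each $n$ there is a constant $C_0$ with the following property. Let $M_0$ be
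a closed immersed surface in $\R^n$ and $\varepsilon>0$. Assume that
$\Theta(M_0;y,s)\leq\Lambda$ for all $y\in\R^n$ and all $s\leq2\varepsilon$. Then
the mean curvature flow of $M_0$ exists smoothly on $[0,\varepsilon]$ and
satisfies $t\,|A|^2\leq C_0$ there.
\end{proposition}

\begin{proof}
By scaling we may take $\varepsilon=1$. Because of (F1) it suffices to prove the
estimate at those times $t\leq1$ at which the flow exists. For these times (F2)
gives
\begin{equation}\label{later}
\Theta(M_t;y,s)\leq\Theta(M_0;y,s+t)\leq\Lambda\qquad\mbox{for all }s\leq1 .
\end{equation}

Suppose that there is no such constant. Then we find flows $M^k_t$ satisfying the
hypothesis, times $t_k\leq1$ and points $x_k\in M^k_{t_k}$ as follows. The
function $t|A|^2$ attains its maximum over $[0,t_k]$ at $(x_k,t_k)$, and with
$a_k:=|A|(x_k,t_k)$ we have $t_ka_k^2\to\infty$. In particular $a_k\to\infty$.

We translate $(x_k,t_k)$ to $(0,0)$ and dilate parabolically by the factor $a_k$.
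The new flows have $|A|^2\leq2$ on $[-t_ka_k^2/2,0]$. By \eqref{later} their
Gaussian integrals are at most $\Lambda$ at all scales $s\leq a_k^2$. A
subsequence converges smoothly to a flow $\widehat M_t$, $t\leq0$, of properly
immersed surfaces with
$$|A|^2\leq2,\qquad|A|(0,0)=1,\qquad\lambda(\widehat M_t)\leq\Lambda .$$

The function $s\mapsto\Theta(\widehat M_{-s};0,s)$ is nondecreasing and at least
$1$. The varifold $S$ given by (F3) is therefore not zero, and
$\lambda(S)\leq\Lambda$. By Lemma~\ref{weaklemma} we have $\Theta(S;0,1)=1$, so
the function is constant. By (F2), $\widehat M_t=\sqrt{-t}\,\widehat M_{-1}$ for
$t<0$. The curvature stays bounded as $t\nearrow0$, so it vanishes identically.
This contradicts $|A|(0,0)=1$.
\end{proof}

\begin{proof}[Proof of Main Theorem I]
Assume $\cW(F)\leq9\pi/2$. We have to show that $N$ is a sphere. By \cite{LY82},
$F$ is an embedding. We apply Lemma~\ref{gaugelemma} to $M=F(N)$. Here
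$w\leq1/8$, and so
$$\frac{5+8w}{3\sqrt e}\leq\frac2{\sqrt e}=1.2130\ldots<\Lambda .$$
By part (b) there are $\varepsilon>0$ and $j_0$ such that
$\Theta(M^j;y,s)\leq\Lambda$ for all $j\geq j_0$, all $y$ and all
$s\leq2\varepsilon$. By Proposition~\ref{flowprop} the flows $M^j_t$ starting at
$M^j$ exist on $[0,\varepsilon]$ and satisfy $t|A|^2\leq C_0$.

For fixed $s$, part (a) shows that $\Theta(M^j;y,s)\to\Theta(S^2;y,s)$ uniformly
in $y$. Hence we can choose $t_j\to0$ so slowly that
$$\sup_y\bigl|\Theta(M^j;y,t_j)-\Theta(S^2;y,t_j)\bigr|\to0 .$$
Let $x_j\in M^j_{t_j}$ be arbitrary points. By (F2) we have
$\Theta(M^j;x_j,t_j)\geq1$, and thus $\liminf\Theta(S^2;x_j,t_j)\geq1$. On the
other hand, as $t\to0$,
$$\Theta(S^2;y,t)=e^{-\dist(y,S^2)^2/4t}+o(1)\qquad\mbox{uniformly in }y .$$
It follows that
\begin{equation}\label{close}
\max_{x\in M^j_{t_j}}\dist(x,S^2)=o(\sqrt{t_j}).
\end{equation}

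Now dilate $M^j_{t_j}$ about any of its points by the factor $t_j^{-1/2}$. The
result has $|A|^2\leq C_0$. Near that point it therefore contains a graph, with
bounded second derivatives, over a disk of fixed radius in its tangent plane. By
\eqref{close} this graph lies within distance $o(1)$ of the dilated tangent plane
of $S^2$ at the nearest point. So the angle between the two planes tends to zero,
uniformly in the chosen point.

For large $j$ the nearest point projection $M^j_{t_j}\to S^2$ is therefore a
local diffeomorphism. It defines a covering map from the closed connected
surface $N$ to $S^2$. Thus $N$ is diffeomorphic to $S^2$.
\end{proof}

\section{Controlling the codimension of self-shrinkers}\label{shrinksec}

The aim of this section is the following estimate.

\begin{theorem}\label{codimtheo}
A connected two-dimensional self-shrinker $S\subset\R^n$ with
$\lambda(S)\leq\Lambda$ lies in a linear subspace of dimension three.
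\end{theorem}

Main Theorem~II follows from it. Indeed, Bernstein and Wang
\cite[Corollary~1.2]{BW17} proved that a self-shrinker in $\R^3$ other than a
plane, a round sphere or a round cylinder has larger entropy than the cylinder.
The sphere has entropy $4/e$ and the cylinder has entropy $\sqrt{2\pi/e}$. Both
numbers exceed $1.47$.

Let $S$ be as in Theorem~\ref{codimtheo}. The entropy bound implies that $S$ has
quadratic area growth. We put $m:=\Theta(S;0,1)\leq\Lambda$ and equip $S$ with
the probability measure
$$d\mu:=\frac1{4\pi m}\,e^{-|x|^2/4}\darea .$$
All polynomials belong to $L^2(\mu)$. The operator
$L:=\divg_S\nabla-\frac12\langle x,\nabla\,\cdot\,\rangle$ is symmetric with
respect to $\mu$. Since $S$ is complete, $L$ is essentially self-adjoint on
$C_c^\infty(S)$, and every smooth $u$ with $u,Lu\in L^2(\mu)$ lies in the domain
of its closure \cite[Chapter~11]{Gri09}.

For a smooth function $\varphi$ on $\R^n$ the self-shrinker equation gives
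\begin{equation}\label{ambient}
L\varphi=\tr_{TS}D^2\varphi-\tfrac12\langle x,D\varphi\rangle .
\end{equation}
So linear functions are eigenfunctions of $-L$ with eigenvalue $1/2$. With
$z:=|x|^2$ we also get $L(z-4)=-(z-4)$. Consequently
\begin{equation}\label{moments}
\int z\,d\mu=4,\qquad
\int(z-4)^2\,d\mu=\int|\nabla z|^2\,d\mu\leq4\int z\,d\mu=16 .
\end{equation}

Let $d$ be the dimension of the linear span of $S$. The restrictions of linear
functions to $S$ form a space of dimension $d$. Choose a basis $f_1,\dots,f_d$
which is orthonormal in $L^2(\mu)$, and set
$$K:=f_1^2+\dots+f_d^2,\qquad\mbox{so that}\qquad\int K\,d\mu=d .$$

\begin{proposition}\label{heatprop}
For every $q\in\,]0,1[$ we have at every point of $S$
$$1+qK+\frac{q^2}{16}(z-4)^2\leq
\frac{\Lambda}{1-q^2}\,\exp\Bigl(\frac{qz}{2(1+q)}\Bigr).$$
\end{proposition}

\begin{proof}
Let $p_\tau(x,y)$ be the kernel of $e^{\tau L}$ with respect to $\mu$. We write
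$q=e^{-\tau/2}$ and $b=1-q^2$, and we define
$$E_\tau(x,y):=\frac1{4\pi b}\,e^{-|\xi|^2/4b},\qquad \xi:=y-qx .$$
Fix $y$. Using \eqref{ambient} in the variable $x$ we compute
\begin{align*}
\frac{\partial_\tau E}{E}&=-\frac{q^2}{b}+\frac{q^2|\xi|^2}{4b^2}
-\frac{q\langle\xi,x\rangle}{4b},\\
\frac{LE}{E}&=-\frac{q^2}{b}+\frac{q^2|\xi^\top|^2}{4b^2}
-\frac{q\langle\xi,x\rangle}{4b}.
\end{align*}
Hence $(\partial_\tau-L)E\geq0$.

For a nonnegative $\varphi\in C_c^\infty(S)$ the function
$$v(x,\tau):=\int_SE_\tau(x,y)\varphi(y)\darea(y)$$
is thus a nonnegative supersolution of the heat equation of $L$. It converges
locally uniformly to $\varphi$ as $\tau\to0$, because $S$ is a smooth properly
embedded surface. The heat semigroup lies below every such supersolution
\cite[Theorem~8.1]{Gri09}, so $e^{\tau L}\varphi\leq v$. This means
$p_\tau(x,y)\leq4\pi m\,e^{|y|^2/4}E_\tau(x,y)$. On the diagonal we obtain
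\begin{equation}\label{upper}
p_\tau(x,x)\leq\frac{m}{1-q^2}\,\exp\Bigl(\frac{qz}{2(1+q)}\Bigr).
\end{equation}

If $u_i$ are orthonormal eigenfunctions of $-L$ with eigenvalues $\mu_i$, then
Bessel's inequality gives
$$p_\tau(x,x)=\int p_{\tau/2}(x,y)^2\,d\mu(y)\geq\sum_ie^{-\mu_i\tau}u_i(x)^2 .$$
We use the functions $1,f_1,\dots,f_d$ and, unless it vanishes identically, the
normalization of $z-4$. By \eqref{moments} we get
$$p_\tau(x,x)\geq1+qK+\frac{q^2}{16}(z-4)^2 .$$
Together with \eqref{upper} and $m\leq\Lambda$ this is the assertion.
\end{proof}

We are free to choose $q$ differently at different points. The next lemma makes
this choice. Set
$$Q(z):=\frac{16}{25}+\frac45\,z+\frac{(z-4)^2}{100}.$$

\begin{lemma}\label{numlemma}
For every $z\geq0$ there is $q\in\,]0,1[$ such that
$$h_q(z):=1+q\,Q(z)+\frac{q^2}{16}(z-4)^2
-\frac{\Lambda}{1-q^2}\,\exp\Bigl(\frac{qz}{2(1+q)}\Bigr)>0 .$$
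\end{lemma}

\begin{proof}
For fixed $q$, and with $\beta:=q/(2(1+q))$, the second derivative
$$h_q''(z)=\frac q{50}+\frac{q^2}8-\frac{\Lambda\beta^2}{1-q^2}\,e^{\beta z}$$
is decreasing in $z$. So $h_q$ is positive on an interval $[z_0,z_1]$ as soon as
$h_q''(z_0)<0$, $h_q(z_0)>0$ and $h_q(z_1)>0$. The following values, rounded to
four decimal places, cover $[0,12]$.
$$\begin{array}{c|c|c|c|c|c}
[z_0,z_1]&q&\beta&h_q''(z_0)&h_q(z_0)&h_q(z_1)\\ \hline
{}[0,3]&2/5&1/7&-0.0015&0.0336&0.0096\\
{}[3,7]&1/4&1/10&-0.0047&0.0170&0.0078\\
{}[7,10]&1/6&1/14&-0.0037&0.0102&0.0097\\
{}[10,12]&1/8&1/18&-0.0022&0.0089&0.0184
\end{array}$$

For $z\geq12$ we take $q=4/(3z-4)\leq1/8$. Then $\beta z=2/3$, and the term
subtracted in $h_q$ is at most $\frac{64}{63}\Lambda e^{2/3}<2.405$. Furthermore
$$\frac q{16}(z-4)^2=\frac{(z-4)^2}{12\,(z-4/3)}\geq\frac{z-20/3}{12}.$$
Therefore
$$\frac{h_q(z)}q\geq Q(z)+\frac{z-20/3}{12}-1.405\cdot\frac{3z-4}4
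\geq0.01\,z^2-0.251\,z+1.64 .$$
The last polynomial has negative discriminant, so it is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{codimtheo}]
Proposition~\ref{heatprop} and Lemma~\ref{numlemma} show that $K<Q(z)$ at every
point of $S$. We integrate and use \eqref{moments}:
$$d=\int K\,d\mu<\int Q(z)\,d\mu\leq\frac{16}{25}+\frac{16}5+\frac{16}{100}=4 .$$
Hence $d\leq3$.
\end{proof}

\section{A sharp estimate for the entropy}

The other value of $\sigma$ in Lemma~\ref{gausslemma} compares the entropy and the
Willmore integral of a closed surface with the best possible constant.

\begin{corollary}
Every closed immersed surface $M$ in $\R^n$ satisfies
$$\cW(M)\geq\pi e\,\lambda(M).$$
Equality holds for all minimal surfaces in round spheres.
\end{corollary}

\begin{proof}
The inequality is Lemma~\ref{gausslemma} with $C_1=4/e$. If $M$ is minimal in the
unit sphere $S^{n-1}$, then $|H|=1$. Hence
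$\Theta(M;0,1/4)=\area(M)/(\pi e)=\cW(M)/(\pi e)$.
\end{proof}

\section{The limits of the method}\label{limitsec}

The number $\Lambda$ enters Section~\ref{willsec} only through Main Theorem~II
and the inequality $\Lambda<3/2$. Suppose that Main Theorem~II holds with some
$\Lambda'<4/e$ in place of $1.215$. Then the same proof gives
$$\cW(F)\geq4\pi+\frac\pi2\bigl(3\sqrt e\,\Lambda'-5\bigr)$$
for all closed connected surfaces other than spheres. The shrinking round sphere
shows that $\Lambda'$ cannot reach $4/e$. As $\Lambda'\nearrow4/e$ the bound tends
to approximately $5.14\,\pi$.

A sharp form of Main Theorem~II would thus take the bound in Main Theorem~I past
$5\pi$, in every genus and codimension. Reaching $6\pi$ requires a further idea.

\begin{thebibliography}{CIMW13}

\bibitem[All72]{All72} W.~K. Allard, \emph{On the first variation of a varifold},
Ann. of Math. \textbf{95} (1972), 417--491.

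\bibitem[Amm00]{Amm00} B.~Ammann, \emph{The Willmore conjecture for immersed tori
with small curvature integral}, Manuscripta Math. \textbf{101} (2000), 1--22.

\bibitem[BK26]{BK26} J.~Bernstein and D.~Ketover, \emph{Willmore energy and minimal
fillings}, arXiv:2610.26331.

\bibitem[BW17]{BW17} J.~Bernstein and L.~Wang, \emph{A topological property of
asymptotically conical self-shrinkers of small entropy}, Duke Math. J.
\textbf{166} (2017), 403--435.

\bibitem[CLW26]{CLW26} A.~Carlotto, Y.~Li and Z.~Wang, \emph{Morse index
characterization of the Veronese projective plane}, arXiv:2610.35820.

\bibitem[CLY84]{CLY84} S.-Y. Cheng, P.~Li and S.-T. Yau, \emph{Heat equations on
minimal submanifolds and their applications}, Amer. J. Math. \textbf{106} (1984),
1033--1065.

\bibitem[CIMW13]{CIMW13} T.~H. Colding, T.~Ilmanen, W.~P. Minicozzi~II and B.~White,
\emph{The round sphere minimizes entropy among closed self-shrinkers},
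J. Differential Geom. \textbf{95} (2013), 53--69.

\bibitem[CM12]{CM12} T.~H. Colding and W.~P. Minicozzi~II, \emph{Generic mean
curvature flow I; generic singularities}, Ann. of Math. \textbf{175} (2012),
755--833.

\bibitem[CM20]{CM20} T.~H. Colding and W.~P. Minicozzi~II, \emph{Complexity of
parabolic systems}, Publ. Math. IH\'ES \textbf{132} (2020), 83--135.

\bibitem[Gri09]{Gri09} A.~Grigor'yan, \emph{Heat kernel and analysis on manifolds},
AMS/IP Studies in Advanced Mathematics 47, 2009.

\bibitem[Hui90]{Hui90} G.~Huisken, \emph{Asymptotic behavior for singularities of
the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem[Ilm94]{Ilm94} T.~Ilmanen, \emph{Elliptic regularization and partial
regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108}
(1994), no.~520.

\bibitem[IW15]{IW15} T.~Ilmanen and B.~White, \emph{Sharp lower bounds on density
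for area-minimizing cones}, Camb. J. Math. \textbf{3} (2015), 1--18.

\bibitem[Kus96]{Kus96} R.~Kusner, \emph{Estimates for the biharmonic energy on
unbounded planar domains, and the existence of surfaces of every genus that
minimize the squared-mean-curvature integral}, in: Elliptic and parabolic methods
in geometry, A~K~Peters, 1996, 67--72.

\bibitem[KLS10]{KLS10} E.~Kuwert, Y.~Li and R.~Sch\"atzle, \emph{The large genus
limit of the infimum of the Willmore energy}, Amer. J. Math. \textbf{132} (2010),
37--51.

\bibitem[LY82]{LY82} P.~Li and S.-T. Yau, \emph{A new conformal invariant and its
applications to the Willmore conjecture and the first eigenvalue of compact
surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem[MN14]{MN14} F.~C. Marques and A.~Neves, \emph{Min-max theory and the
Willmore conjecture}, Ann. of Math. \textbf{179} (2014), 683--782.

\bibitem[MR86]{MR86} S.~Montiel and A.~Ros, \emph{Minimal immersions of surfaces by
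the first eigenfunctions and conformal area}, Invent. Math. \textbf{83} (1986),
153--166.

\bibitem[NW26]{NW26} R.~Ni and P.~Wang, \emph{The Willmore conjecture for $2$-tori
in the $n$-sphere}, arXiv:2612.14351.

\bibitem[Sim93]{Sim93} L.~Simon, \emph{Existence of surfaces minimizing the
Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\bibitem[Smo12]{Smo12} K.~Smoczyk, \emph{Mean curvature flow in higher codimension:
introduction and survey}, in: Global differential geometry, Springer Proc. Math.
17, 2012, 231--274.

\bibitem[Whi97]{Whi97} B.~White, \emph{Stratification of minimal surfaces, mean
curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997),
1--35.

\bibitem[Whi05]{Whi05} B.~White, \emph{A local regularity theorem for mean
curvature flow}, Ann. of Math. \textbf{161} (2005), 1487--1519.

\end{thebibliography}
\end{document}
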